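# A complete classification of Markov chains under finitary isomorphism with finite expected coding length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the invariants found by Krieger, Parry, Schmidt and Tuncel in 1981–84 classify finite irreducible Markov chains up to finitary isomorphism with finite expected coding length. When the invariants agree there is a magic word isomorphism, whose coding lengths have exponential tails in both directions. This proves the Good Finitary Conjecture. We also determine when one chain is a finitary factor, with exponential tails, of another chain of the same entropy.

## 1. Introduction

### Definitions

A *chain* $P$ is a finite strongly connected directed multigraph with edge probabilities $p(e)>0$ that sum to 1 at each vertex. It defines a stationary Markov measure $\mu_P$ on the space $X_P$ of bi-infinite paths, with shift $T$. Every irreducible stochastic matrix gives a chain, and passing between vertex and edge sequences changes coding lengths by a bounded amount.

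For a path $\gamma$, let $|\gamma|$ be its length and $p(\gamma)$ the product of its edge probabilities. Put $\operatorname{wt}(\gamma)=(|\gamma|,\log p(\gamma))$. We use two invariants:

- $\beta_P(s)$ is the spectral radius of the matrix $P_s(i,j)=\sum_{e:i\to j}p(e)^s$, for $s\in\mathbb R$.
- $\Lambda_P$ is the subgroup of $\mathbb Z\times\mathbb R$ generated by the weights $\operatorname{wt}(\gamma)$ of closed paths.

The group $\Lambda_P$ packages the classical group invariants. Its projections are $d\mathbb Z$, where $d$ is the period, and $\log\Gamma_P$. Its fibre over $0$ is $\log\Delta_P$, where $\Delta_P$ is the group of ratios of probabilities of closed paths of equal length. Its fibre over $d$ is the logarithm of the distinguished coset, written $c_P\Delta_P$ when $d=1$. Conversely, the period, $\Delta_P$ and this coset determine $\Lambda_P$.

A *homomorphism* $\varphi:P\to Q$ is a measurable shift-commuting map taking $\mu_P$ to $\mu_Q$. Its *coding length* $r_\varphi(x)$ is the least $r$ such that $\varphi(\cdot)_0$ is a.e. constant on the cylinder given by $x_{[-r,r]}$. The map is *finitary* if $r_\varphi<\infty$ a.e.

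A path $\Omega$ is a *magic word* for $\varphi$ if, on a set of full measure, every input segment $\Omega\gamma\Omega$ determines the output at the positions occupied by $\Omega\gamma$. A *magic word isomorphism* is an isomorphism such that it and its inverse both have a magic word. Waiting times for a word in a finite chain have exponential tails, so a magic word gives $\mu_P(r_\varphi>n)\le Ce^{-cn}$.

### Previous results

Keane and Smorodinsky [KS] proved that chains with equal entropy and period are finitarily isomorphic. Parry [P] showed that the expected coding lengths cannot always be finite. Work of Krieger [K], Parry and Schmidt [PS] and Schmidt [S], the last using Tuncel's function $\beta$ [T], gave the following theorem.

> **Necessity theorem.** If two aperiodic chains admit an isomorphism $\varphi$ with $r_\varphi$ and $r_{\varphi^{-1}}$ integrable, then they have the same $\Gamma$, $\Delta$, $c\Delta$ and $\beta$.

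The converse was then conjectured; see [Se, Conjecture 1] and the section "The Good Finitary Conjecture for Markov shifts" of Boyle's problem list [B]. To my knowledge, the best general result is that of Mouat and Tuncel [MoT]. They construct the isomorphism under an additional hypothesis, an exact identity between weighted path counts of the two chains (see [Se, Theorem 7]). The case of measures of maximal entropy is classical [AM], and Boyle, Buzzi and Gómez [BBG] extended it to strongly positive recurrent countable shifts. Gómez [Go] described magic word isomorphisms in terms of elementary matrix operations.

For homomorphisms, Harvey, Holroyd, Peres and Romik [HHPR] obtained exponential tails when the entropy strictly drops. Angel and Spinka [AS] asked whether the entropy gap can be removed. At equal entropy, Harvey and Peres [HP] proved that $\mathbb E\,r_\varphi^{1/2}<\infty$ forces equal informational variances. Gabor [Ga] proved that exponential tails force two i.i.d. processes of equal entropy to agree up to a permutation of symbols.

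### New results

**Theorem A.** *For chains $P$ and $Q$, the following are equivalent.*

1. *$\beta_P=\beta_Q$ and $\Lambda_P=\Lambda_Q$.*
2. *There is an isomorphism with finite expected coding length in both directions.*
3. *There is an isomorphism whose coding length has exponential tails in both directions.*
4. *There is a magic word isomorphism.*

**Theorem B.** *For chains $P$ and $Q$ of equal entropy, the following are equivalent.*

1. *$\beta_P=\beta_Q$ and $\Lambda_P\subseteq\Lambda_Q$.*
2. *There is a homomorphism $P\to Q$ whose coding length has all moments finite.*
3. *There is a homomorphism $P\to Q$ whose coding length has exponential tails.*
4. *There is a homomorphism $P\to Q$ with a magic word.*

Theorem A proves the conjecture. Theorem B says exactly when the entropy gap can be removed for finite-state source and target. It contains the one-dimensional case of Gabor's theorem.

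### Method

Harvey and Peres compare the fluctuations of the information in source and target words, and show that any mismatch must be paid for at the ends of the words. In their constructions they match words of equal probability and track the unmatched words by generating functions.

We make the comparison at all exponential tilts simultaneously and use it to construct a code. When the invariants agree, the mismatch is described by power series that are small at every tilt (§4). A local central limit estimate shows that a fixed increase in length and weight absorbs any such series, coefficient by coefficient (§3). This gives an exact matching of blocks (§§5–6). Theorem B also uses the information inequality of [HP] directly (§7).

Comparing periodic orbit counts and inducing on a subset of return loops are ideas from [BBG] and [Go]. The main new ingredient is Proposition 4, together with estimates that are uniform over all tilts.

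## 2. Labelled graphs and tilts

A *labelled graph* $G=(V,E)$ is a finite strongly connected directed multigraph with a base vertex $o$ and labels $\ell(e)\in\mathbb Z^k$, where $k\ge0$. Put $v(e)=(1,\ell(e))$ and extend $v$ additively to paths. Call $G$ *full* if the vectors of its closed paths generate $\mathbb Z^{1+k}$. A full graph is aperiodic.

A *loop* is a possibly empty path from $o$ to $o$. A *letter* is a first-return loop. Every loop is uniquely a word in letters. Every element of the group generated by closed-path vectors is a difference of two loop vectors.

For $v=(n,\ell)$ write $n(v)=n$ and $z^v=t^nx^\ell$, with $x=(x_1,\dots,x_k)$. Our series lie in $\mathbb Z[x_1^{\pm1},\dots,x_k^{\pm1}][[t]]$. We write $S[v]$ for the coefficient of $z^v$ in $S$. Inequalities between series are coefficientwise. The series of a set of paths is $\sum_\gamma z^{v(\gamma)}$, and $F_G$ denotes the series of all loops.

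Let $A(x)_{ij}=\sum_{e:i\to j}x^{\ell(e)}$. For $\theta\in\mathbb R^k$, let $\rho(\theta)$ be the Perron eigenvalue of $A(e^\theta)$, and let $\psi$ be a positive right eigenvector. The function $\rho$ is real analytic. Put
$$\hat\theta=(-\log\rho(\theta),\theta),\qquad M=M(\theta)=e^{1+|\theta|}.$$

**Convention.** Positive constants $c,C$ may change from line to line. They may depend on the graphs and other fixed data, but never on $\theta$, $n$ or $v$. Since $M\ge e$, constant factors can be absorbed into powers of $M$.

The *tilted chain* gives an edge $e:i\to j$ the probability
$$p_\theta(e)=\frac{e^{\theta\cdot\ell(e)}\psi_j}{\rho(\theta)\psi_i}.$$
Let $\pi_\theta(e)$ be the stationary probability of $e$. Telescoping, and the formula for the derivative of a simple eigenvalue, give
$$p_\theta(\gamma)=e^{\hat\theta\cdot v(\gamma)}\quad(\gamma\text{ closed}),\qquad \nabla\log\rho(\theta)=\sum_e\pi_\theta(e)\ell(e).\tag{1}$$
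We also have
$$p_\theta(e)\ge\pi_\theta(e)\ge M^{-C}.\tag{2}$$
Indeed, $\rho\le M^C$, and the eigenvector equation gives $\psi_j/\psi_i\le M^C$ along edges. By connectivity such a bound holds for all pairs $i,j$, so $p_\theta(e)\ge M^{-C}$. Some vertex has stationary probability at least $1/|V|$, and following a short path from it gives (2).

**Lemma 1.** *If $G$ is full and is not a single cycle, there is a loop $U$ with $p_\theta(U)\le M^{-c}$ for all $\theta$.*

*Proof.* Let $U$ be the concatenation of loops $\gamma_j$ whose vectors span $\mathbb R^{1+k}$. Each $\hat\theta\cdot v(\gamma_j)$ is nonpositive by (1). Hence
$$-\log p_\theta(U)=\sum_j|\hat\theta\cdot v(\gamma_j)|\ge c|\hat\theta|.$$
The function $|\hat\theta|$ is continuous and at least $|\theta|$. It never vanishes, because $\rho(0)>1$. So it is at least $c(1+|\theta|)$. ∎

## 3. Local estimates and absorption

In this section $G$ is full and $F=F_G$.

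**Lemma 2.** *For all $\theta$ and all $v$ with $n=n(v)\ge0$,*
$$F[v]\,e^{\hat\theta\cdot v}\le M^C(1+n)^{-k/2}.$$

*Proof.* The left side is the probability that the first $n$ steps of the tilted chain from $o$ form a loop with vector $v$. We may therefore assume $k\ge1$.

By fullness, for each $j\le k$ there are two loops of equal length whose labels differ by the $j$th unit vector. By aperiodicity there is then an $L$ such that, for every $j$ and every starting vertex, two paths of length $L$ to $o$ have labels differing by that unit vector. Each of these paths has probability at least $M^{-C}$.

For $\xi\in[-\pi,\pi]^k$, form the matrix with edge weights $p_\theta(e)e^{\mathrm i\xi\cdot\ell(e)}$. Choose $j$ maximizing $|\xi_j|$. Cancellation between the two paths bounds every absolute row sum of the $L$th power of this matrix by
$$1-M^{-C}\bigl(2-|1+e^{\mathrm i\xi_j}|\bigr)\le 1-M^{-C'}|\xi|^2.$$
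By Fourier inversion, our probability is at most
$$(2\pi)^{-k}\int_{[-\pi,\pi]^k}\exp\bigl(-M^{-C'}\lfloor n/L\rfloor|\xi|^2\bigr)\,d\xi\le M^{C''}(1+n)^{-k/2}.\qquad∎$$

The matching lower bound must hold even when $n$ is small compared with $M$. We obtain it by counting paths.

**Lemma 3.** *There are $w_0\in\mathbb Z^{1+k}$ and $C$ with the following property. If $v=(n,\ell)\in\mathbb Z^{1+k}$, $n\ge1$ and $\ell=n\nabla\log\rho(\theta)$, then*
$$F[v+w_0]\,e^{\hat\theta\cdot v}\ge M^{-C}n^{-k/2}.$$

*Proof.* **Choosing edge counts.** A *circulation* is a vector $m\in\mathbb R^E$ with equal inflow and outflow at each vertex. Write $v(m)=\sum_em_ev(e)$. The integer circulations form a lattice of rank $|E|-|V|+1$. By fullness, $v$ maps this lattice onto $\mathbb Z^{1+k}$. Its kernel $\mathcal Z$ has rank $|E|-|V|-k$, and spans the kernel of $v$ on real circulations.

By (1), $\lambda=n\pi_\theta$ is a real circulation with $v(\lambda)=v$. Take an integer preimage of $v$, and round its difference from $\lambda$ in a fixed basis of $\mathcal Z$. This gives an integer circulation $m^0$ with $v(m^0)=v$ and $\|m^0-\lambda\|_\infty\le C_0$.

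Fix a loop that uses every edge at least $C_0+2$ times. Let $g$ be its vector of edge counts, and put $w_0=v(g)$. Consider the circulations
$$m=m^0+g+y,\qquad y\in\mathcal Z,\quad\|y\|_\infty\le\min_e\sqrt{\lambda_e}.$$
By (2), their number is at least
$$M^{-C}n^{(|E|-|V|-k)/2}.\tag{3}$$
Each satisfies $v(m)=v+w_0$ and
$$\max(1,\lambda_e/2)\le m_e\le Cn,\qquad |m_e-\lambda_e|\le\sqrt{\lambda_e}+C.\tag{4}$$
The first inequality follows from $m_e\ge\lambda_e-\sqrt{\lambda_e}+2$.

**Counting loops with edge counts $m$.** We use the last-exit argument from the BEST theorem on Euler tours. Fix a spanning tree directed towards $o$. At each vertex $i$, order the multiset containing $m_e$ copies of each outgoing edge $e$. If $i\ne o$, require the last entry to be the tree edge.

Start at $o$ and follow these lists until no exit remains. By balance, the walk stops at $o$. If another vertex had an unused exit, a copy of its tree edge would be unused, so the next vertex in the tree would also have an unused exit. Continuing to $o$ gives a contradiction. Thus the walk has edge counts $m$. Different lists give different walks.

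Let $d_i$ and $\nu_i$ be the total outflows of $m$ and $\lambda$ at $i$. The restriction on the last entry retains a fraction $m_e/d_i\ge M^{-C}$ of the orderings at $i$. Also $\lambda_e=\nu_ip_\theta(e)$ when $e$ leaves $i$. So the loops with edge counts $m$ have total $p_\theta$-weight at least
$$M^{-C}\prod_i d_i!\prod_e\frac{p_\theta(e)^{m_e}}{m_e!}
=M^{-C}\,\frac{\prod_e\operatorname{Poi}(\lambda_e;m_e)}{\prod_i\operatorname{Poi}(\nu_i;d_i)},\tag{5}$$
where $\operatorname{Poi}(a;j)=e^{-a}a^j/j!$.

Stirling's formula gives $\operatorname{Poi}(\nu_i;d_i)\le d_i^{-1/2}\le M^Cn^{-1/2}$ and
$$\operatorname{Poi}(\lambda_e;m_e)\ge c\,m_e^{-1/2}e^{-I_e},\qquad I_e=m_e\log\frac{m_e}{\lambda_e}-m_e+\lambda_e.$$
If $\lambda_e\ge1$, then $I_e\le(m_e-\lambda_e)^2/\lambda_e\le C$ by (4). If $\lambda_e<1$, then $m_e\le C$ and $\lambda_e\ge M^{-C}$, so $I_e\le C\log M$. Hence (5) is at least $M^{-C}n^{-(|E|-|V|)/2}$.

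Multiplying by (3) gives $F[v+w_0]e^{\hat\theta\cdot(v+w_0)}\ge M^{-C}n^{-k/2}$. Finally, $e^{\hat\theta\cdot w_0}\le1$ because $w_0$ is a loop vector. ∎

**Proposition 4 (absorption).** *Let $S$ be a series with nonnegative integer coefficients, and let $u\in\mathbb Z^{1+k}$ have $n(u)\ge1$. Suppose that for all $\theta$,*
$$\sum_vS[v]\,(1+n(v))^{k/2}e^{\hat\theta\cdot v}\le M^C,\qquad e^{\hat\theta\cdot u}\le M^{-c}.\tag{6}$$
*Then for each $w\in\mathbb Z^{1+k}$ and all sufficiently large $N$,*
$$z^{Nu+w}SF\le F.$$

*Proof.* Lemma 2, hypothesis (6) and the inequality $1+n_1+n_2\le(1+n_1)(1+n_2)$ give
$$(SF)[v]\,e^{\hat\theta\cdot v}\le M^{C_1}(1+n(v))^{-k/2}\quad\text{for all }\theta.\tag{7}$$
Fix $v$ with $(SF)[v]\ge1$, and put $v'=v+Nu+w-w_0$. For $N$ large, independently of $v$, we have $1\le n(v')\le CN(1+n(v))$. Moreover,
$$e^{\hat\theta\cdot v'}\le M^{C_2-cN}e^{\hat\theta\cdot v}\le M^{C_1+C_2-cN}.$$
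If $cN>C_1+C_2$, the function $\theta\mapsto\hat\theta\cdot v'$ therefore attains its maximum. At a maximizer its gradient vanishes, which is the hypothesis of Lemma 3 for $v'$. At this $\theta$, Lemma 3 and (7) give
$$\begin{aligned}F[v+Nu+w]&\ge M^{-C_3}\,n(v')^{-k/2}e^{-\hat\theta\cdot v'}\\&\ge M^{cN-C_1-C_2-C_3}(CN)^{-k/2}\,(SF)[v].\end{aligned}$$
The constants do not depend on $N$ or $v$, and $M\ge e$. So the factor multiplying $(SF)[v]$ is at least 1 for all large $N$. ∎

## 4. The mismatch between two graphs

The passage from $\beta$ to a function of several variables goes back to Marcus and Tuncel [MaT]. We include a proof of the version we need.

**Lemma 5.** *Let $G_1,G_2$ be graphs labelled in $\mathbb Z^k$, not necessarily full. Suppose that $\theta^0$ has rationally independent coordinates and that $\rho_1(s\theta^0)=\rho_2(s\theta^0)$ for all real $s$. Then $\rho_1=\rho_2=:\rho$. Moreover, the characteristic polynomials of $A_1(x)$ and $A_2(x)$ have a common monic factor $\Pi(\lambda,x)$ with $\Pi(\rho(\theta),e^\theta)=0$ for all $\theta$.*

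*Proof.* Factor each characteristic polynomial into monic irreducibles over the unique factorization domain $\mathbb R[x_1^{\pm1},\dots,x_k^{\pm1}]$. By analyticity, one factor $\Pi_i$ satisfies $\Pi_i(\rho_i(\theta),e^\theta)=0$ identically.

The resultant of $\Pi_1$ and $\Pi_2$ is a Laurent polynomial that vanishes at $x=e^{s\theta^0}$ for all $s$. The functions $s\mapsto e^{s\theta^0\cdot\ell}$, $\ell\in\mathbb Z^k$, are linearly independent, so the resultant is zero. Hence $\Pi_1=\Pi_2$. Each Perron eigenvalue is thus an eigenvalue of the other matrix, and the two are equal. ∎

For the rest of this section, assume that $G_1,G_2$ satisfy Lemma 5, are full, and are not single cycles. Write $F_i=F_{G_i}$.

An *orbit* is a nonempty closed path that is not a proper power, taken up to rotation. Let $O_i(v)$ count the orbits of $G_i$ that visit $o$ and have vector $v$. Then
$$F_i=\prod_v(1-z^v)^{-O_i(v)}.\tag{8}$$
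This follows from the Euler product for $1/\det(I-tA)$ and Cramer's rule $F=\det(I-tA^o)/\det(I-tA)$, where $A^o$ omits the vertex $o$. Put
$$\delta(v)=|O_1(v)-O_2(v)|,\qquad D_n(\theta)=\sum_{n(v)=n}\delta(v)e^{\hat\theta\cdot v}.$$

**Lemma 6.** *There is $K_0>0$ such that, with $\eta=M^{-K_0}$:*

- *(a) $p_\theta(\gamma)\le e^{-\eta|\gamma|}$ for every closed path in either graph;*
- *(b) $D_n\le C/n$;*
- *(c) $D_n\le Cn^ke^{-\eta n}$.*

*Proof.* (a) Every simple cycle has a vertex with another outgoing edge. By (2), the cycle has probability at most $1-M^{-C}$. The edges of $\gamma$ decompose into at least $|\gamma|/|V|$ simple cycles.

(b) The closed paths of length $n$ in $G_i$ have total $p_\theta$-weight $\rho^{-n}\operatorname{tr}A_i(e^\theta)^n\le|V_i|$. Each orbit accounts for $n$ of them.

(c) Write the characteristic polynomial of $A_i$ as $\Pi\chi_i$. We claim that if $x\in\mathbb C^k$ and $|x_j|=e^{\theta_j}$ for all $j$, then every root of $\chi_i(\cdot,x)$ has modulus less than $\rho(\theta)$.

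For $x=e^\theta$, this holds because the matrix is primitive and its simple Perron root belongs to $\Pi$. For other $x$ we use Wielandt's theorem. It says that a complex matrix dominated entrywise in modulus by an irreducible matrix $A\ge0$ has smaller spectral radius, unless it equals $\omega DAD^{-1}$ with $|\omega|=1$ and $D$ diagonal unitary. In that exceptional case, $\zeta=(x_je^{-\theta_j})_j$ satisfies $\zeta^{\ell(\gamma)}=\omega^{|\gamma|}$ for every closed path. Fullness then forces $\zeta=(1,\dots,1)$. This proves the claim.

Let $g(e^\theta)$ be the maximum of $|\lambda|/\rho(\theta)$ over all such $x$ and all roots $\lambda$ of $\chi_1\chi_2$. Put $g=0$ if there are no roots. By compactness and continuity of roots, $g$ is continuous and $g<1$ on $(0,\infty)^k$. By the Tarski–Seidenberg theorem, $g$ is semialgebraic.

A continuous semialgebraic function on a closed semialgebraic set has at most polynomial growth [BCR, Proposition 2.6.2]. Apply this to $1/(1-g(x))$ on the closed set $\{(x,y):x_j>0,\ x_jy_j=1\text{ for all }j\}$. We obtain $g(e^\theta)\le1-M^{-C}$.

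The roots of $\Pi$ cancel in the difference of traces. So on the torus $|x_j|=e^{\theta_j}$,
$$|\operatorname{tr}A_1(x)^n-\operatorname{tr}A_2(x)^n|\le C\rho(\theta)^n\exp(-nM^{-C}).$$
Let $N_i(v)$ count all closed paths of $G_i$ with vector $v$. The difference of traces has $O(n^k)$ monomials. Bounding each by Fourier inversion gives
$$\sum_{n(v)=n}|N_1(v)-N_2(v)|\,e^{\hat\theta\cdot v}\le Cn^k\exp(-nM^{-C}).$$

The difference $N_i(v)-nO_i(v)$ counts the closed paths that avoid $o$ or are proper powers. From any vertex, the tilted chain hits $o$ within $|V_i|$ steps with probability at least $M^{-C}$. So closed paths of length $n$ avoiding $o$ have total weight at most $C\exp(-nM^{-C'})$. By (a), the length-$n$ powers of closed paths of a given length $m\le n/2$ have total weight at most $|V_i|e^{-\eta(n-m)}$. Summing these bounds, dividing by $n$ and increasing $K_0$ proves (c). ∎

**Proposition 7.** *There are series $E_1,E_2$ with nonnegative integer coefficients and constant term 1 such that*
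$$E_1F_1=E_2F_2.$$
*For each fixed $K\ge2K_0+2$, with $\varepsilon=M^{-K}$, they satisfy*
$$\sum_vE_i[v]\,e^{2\varepsilon n(v)+\hat\theta\cdot v}\le M^C\quad\text{for all }\theta.\tag{9}$$

*Proof.* Define
$$E_i=\prod_v(1-z^v)^{-(\max\{O_1(v),O_2(v)\}-O_i(v))}.$$
The identity follows from (8).

For $\delta(v)\ne0$, put $y_v=e^{2\varepsilon n(v)+\hat\theta\cdot v}$. Since $\varepsilon\le\eta^2/4$, Lemma 6(a) gives $y_v\le e^{-\eta/2}$. The left side of (9) is at most $\prod_v(1-y_v)^{-\delta(v)}$.

If $n>1/\varepsilon$, then $(\eta-2\varepsilon)n\ge\eta n/2\ge\sqrt n$. Parts (b) and (c) of Lemma 6 therefore give
$$\sum_{n(v)=n}\delta(v)y_v\le\begin{cases}C/n,&n\le1/\varepsilon,\\ Cn^ke^{-\sqrt n},&n>1/\varepsilon.\end{cases}$$
Thus $\sum_v\delta(v)y_v\le C\log M$. Also, there is an $n_0$ independent of $\theta$ such that $y_v\le1/2$ whenever $n(v)>n_0$.

The factors with $n(v)>n_0$ contribute at most $\exp(2\sum\delta(v)y_v)\le M^C$. The remaining factors are bounded in number, counted with multiplicity. Each is at most $(1-e^{-\eta/2})^{-1}\le M^C$. ∎

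## 5. A marker that is rare at every tilt

A word is *unbordered* if no nonempty proper prefix is also a suffix. Occurrences of such a word cannot overlap.

Let $W$ be a nonempty unbordered loop, and let $Y$ be the series of loops that avoid $W$. Every loop is uniquely of the form $\gamma_0W\gamma_1\cdots W\gamma_j$, where the $\gamma_i$ are arbitrary loops avoiding $W$. Therefore
$$F_G=\frac{Y}{1-z^{v(W)}Y}.\tag{10}$$

**Lemma 8.** *Let $G$ be full and not a single cycle. For every sufficiently large $K$ there are an unbordered loop $W$, a full labelled graph $H$ and a vector $w$ such that, with $\varepsilon=M^{-K}$,*
$$z^wY\le F_H\le Y,\qquad \rho_H(\theta)\ge e^{-\varepsilon}\rho_G(\theta)\quad\text{for all }\theta.$$

*Proof.* Occurrences and overlaps of loops respect the decomposition into letters, so we may argue with words in letters. Choose distinct letters $a,b$, and take $U$ from Lemma 1. For an integer $N\ge1$ to be chosen, put
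$$W=a^m\,b\,U^N\,bb,$$
where $m$ is two more than the number of letters in $U^N$. A nonempty prefix of $W$ that is also a suffix ends in $b$, and so begins with $a^m$. But $a^m$ occurs only at the start of $W$. Hence $W$ is unbordered.

**The graph $H$.** Consider the finite automaton that follows a path of $G$ from $o$. It records the current vertex and the longest suffix read so far that is a prefix of the edge word $W$. Delete the transitions that complete $W$. Let $H$ be the strongly connected component of the initial state $(o,\varnothing)$, based at that state, with labels inherited from $G$.

The loops of $H$ correspond to those loops of $G$ that avoid $W$ and have no nonempty suffix that is a prefix of $W$. In particular, $F_H\le Y$.

Let $\tau=(ab)^j$ have more letters than $W$. If a loop $\gamma$ avoids $W$, then so does $\gamma\tau$, because $W$ ends in $bb$. No nonempty suffix of $\gamma\tau$ is a prefix of $W$, because $W$ begins with $aa$ and $\tau$ ends in $b$. Thus $\gamma\tau$ is a loop of $H$, and $z^{v(\tau)}Y\le F_H$.

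Taking $\gamma$ to be empty or a single letter shows that every letter vector is a difference of loop vectors of $H$. Hence $H$ is full.

**Its spectral radius.** Evaluate at $x=e^\theta$ and $t=e^\varepsilon/\rho_G(\theta)$. We have $|W|\le CN$, with $C$ independent of $N$ and $K$. Take $K$ so large that $Ce^{-K}\le c/2$, where $c$ comes from Lemma 1. Then take $N\ge2K/c$. For every $\theta$,
$$z^{v(W)}=e^{\varepsilon|W|}p_\theta(W)\le e^{cN/2}M^{-cN}\le M^{-cN/2}\le\varepsilon.$$

Let $f$ be the series of letters. The tilted chain is recurrent, so the letters have total $p_\theta$-weight 1. At our evaluation point, therefore, $f\ge e^\varepsilon>1+\varepsilon$.

Combining $F_G=1/(1-f)$ with (10) gives an identity of nonnegative series,
$$(1+z^{v(W)})Y=1+fY.$$
It follows that $Y$ diverges at our point. So does $F_H$, which forces $t\rho_H(\theta)\ge1$. ∎

## 6. Proof of Theorem A

The implications $(4)\Rightarrow(3)\Rightarrow(2)$ are immediate.

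**Reduction to period one.** Each of (1) and (2) implies that the periods are equal, say to $d$. Let $P'$ have one cyclic class of $P$ as its vertex set, and the paths of length $d$ from that class as its edges. Then $P'$ is aperiodic, and
$$\beta_{P'}=\beta_P^d,\qquad \Lambda_{P'}=\{(n/d,y):(n,y)\in\Lambda_P\}.$$
Define $Q'$ in the same way.

An isomorphism as in (2), composed with a suitable power of the shift, matches the chosen cyclic classes. It then induces such an isomorphism $P'\to Q'$. Conversely, a magic word isomorphism $P'\to Q'$ gives one from $P$ to $Q$, by grouping edges at visits to the chosen classes.

We may thus assume $d=1$. The implication $(2)\Rightarrow(1)$ is now the necessity theorem, and it remains to prove $(1)\Rightarrow(4)$. If $\beta_P(0)=1$, both systems are single points. Otherwise neither graph is a single cycle.

**Step 1: labels.** Fix a base vertex $o$ of $P$ and a path $\sigma_i$ from $o$ to each vertex $i$. For $e:i\to j$, put
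$$\omega(e)=\operatorname{wt}(\sigma_ie)-\operatorname{wt}(\sigma_j).\tag{11}$$
Appending a common return path shows that $\omega(e)\in\Lambda_P$. Around a closed path $\gamma$, these elements sum to $\operatorname{wt}(\gamma)$. Do the same for $Q$.

The common group $\Lambda$ is finitely generated and torsion-free, and it projects onto $\mathbb Z$. So it has a basis $(1,\kappa),(0,\theta^0_1),\dots,(0,\theta^0_k)$, and the $\theta^0_j$ are rationally independent. Label each edge by the last $k$ coordinates of $\omega(e)$ in this basis.

This turns $P,Q$ into full labelled graphs $G_1,G_2$. In either chain, a closed path with vector $(n,\ell)$ has probability
$$\exp(n\kappa+\theta^0\cdot\ell).\tag{12}$$
Taking growth rates of traces gives $\beta_P(s)=e^{s\kappa}\rho_1(s\theta^0)$, and likewise for $Q$. Hence all of §4 applies. Let $E_1,E_2$ be given by Proposition 7.

**Step 2: absorbing the mismatch.** Let $u=v(U)$, where $U$ is given by Lemma 1 for $G_1$. Fix a large $K$. Apply Lemma 8 to $G_i$ to obtain $W_i,Y_i,H_i,w_i$. Write $\hat\theta_i=(-\log\rho_{H_i}(\theta),\theta)$. Then
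$$\hat\theta_i\cdot v\le\varepsilon n(v)+\hat\theta\cdot v\qquad\text{whenever }n(v)\ge0.$$

We check (6) for the graph $H_i$ and the series $E_i$. First, $e^{\hat\theta_i\cdot u}\le e^{\varepsilon|U|}M^{-c}\le M^{-c/2}$, provided $K$ was chosen large enough. Second, $(1+n)^{k/2}\le C\varepsilon^{-k/2}e^{\varepsilon n}$, so (9) gives
$$\sum_vE_i[v]\,(1+n(v))^{k/2}e^{\hat\theta_i\cdot v}\le M^C.$$

Apply Proposition 4 to $H_i$ with $w=-w_i-v(W_i)$. For a single large $N$ and both values of $i$, we get
$$S_i:=z^{Nu}E_iY_i\ \le\ z^{Nu-w_i}E_iF_{H_i}\ \le\ z^{v(W_i)}F_{H_i}\ \le\ z^{v(W_i)}Y_i=:R_i.\tag{13}$$

**Step 3: matching blocks.** The series $R_i$ counts the set of *return words*
$$\mathcal R_i=\{W_i\gamma:\gamma\text{ is a loop avoiding }W_i\}.$$
By (13), we can choose a nonempty subset $\mathcal S_i\subseteq\mathcal R_i$ with series $S_i$.

A *block* is a word of $\mathcal S_i$ followed by zero or more words of $\mathcal R_i\setminus\mathcal S_i$. This decomposition is unique, since $W_i$ is unbordered. By (10), $1-R_i=Y_i/F_i$. So the series of blocks is
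$$\frac{S_i}{1-R_i+S_i}=\frac{z^{Nu}E_iF_i}{1+z^{Nu}E_iF_i}.$$
By Proposition 7, this series is the same for $i=1$ and $i=2$. There is therefore a bijection between the two sets of blocks that preserves $v$. By (12), it preserves length and probability.

**Step 4: the code.** Almost every $P$-sequence splits uniquely into return words, by cutting at the start of each occurrence of $W_1$. Words of $\mathcal S_1$ occur infinitely often in both directions, so the sequence splits uniquely into blocks. Define $\varphi$ by replacing each block, in place, by its partner.

Every bi-infinite concatenation of blocks is parsed back into those same blocks. Thus $\varphi$ is invertible on sets of full measure, and it commutes with the shift.

Consider the event that consecutive blocks $g_1,\dots,g_j$ begin at time 0. It is the disjoint union of the cylinders $[g_1\cdots g_j\,\sigma W_1]$ over $\sigma\in\mathcal S_1$. Its probability is therefore $p(g_1)\cdots p(g_j)$ times the probability that a block begins at 0.

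So, conditionally on a block beginning at 0, the blocks are i.i.d. with law $p(\cdot)$. The system $(X_P,\mu_P)$ is the Kakutani tower over this i.i.d. sequence, with height equal to block length. The same holds for $Q$. Our bijection preserves block laws and heights, so $\varphi$ takes $\mu_P$ to $\mu_Q$.

Finally, fix $\sigma\in\mathcal S_1$ and put $\Omega=\sigma W_1$. A block begins at every occurrence of $\Omega$. In a segment $\Omega\gamma\Omega$, the part $\Omega\gamma$ is thus a concatenation of complete blocks, which can be read off from the segment. Hence $\Omega$ is a magic word for $\varphi$. The same argument applies to $\varphi^{-1}$. ∎

## 7. Proof of Theorem B

Again $(4)\Rightarrow(3)\Rightarrow(2)$ is immediate.

### Sufficiency: $(1)\Rightarrow(4)$

We first show that $\Lambda_P$ has finite index in $\Lambda_Q$. Choose a basis $\theta^0_1,\dots,\theta^0_k$ of the additive group generated by all $\log p(e)$ and $\log q(e)$. Label each edge by the coordinates of its log-probability. This identifies $\Lambda_P$ and $\Lambda_Q$ with subgroups of $\mathbb Z^{1+k}$. By Lemma 5, the two graphs have the same function $\rho$.

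Suppose that $(\alpha,\theta)\in\mathbb R^{1+k}$ is orthogonal to $\Lambda_P$. Computing traces in $P$ gives $\rho(s\theta)=e^{-s\alpha}\rho(0)$. Every closed path $\gamma$ of $Q$ has tilted probability at most 1, so
$$s\,(\alpha,\theta)\cdot v(\gamma)\le|\gamma|\log\rho(0)\quad\text{for all real }s.$$
Thus $(\alpha,\theta)$ is also orthogonal to $\Lambda_Q$. The two ranks agree, so the index is finite.

Take $\omega$ as in (11) for $Q$. Define a chain $\widetilde Q$ on $V_Q\times(\Lambda_Q/\Lambda_P)$ by lifting each edge $e:i\to j$ to edges $(i,g)\to(j,g+\omega(e))$ of probability $q(e)$. Loop weights generate the finite quotient as a group, hence also as a semigroup. So $\widetilde Q$ is strongly connected. Positive eigenvectors lift, so $\beta_{\widetilde Q}=\beta_Q$.

A closed path of $Q$ lifts to a closed path exactly when its weight lies in $\Lambda_P$. Every element of $\Lambda_P$ is a difference of two loop weights of $Q$. By appending a common loop, we can put both weights in $\Lambda_P$. Hence $\Lambda_{\widetilde Q}=\Lambda_P$.

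Theorem A gives a magic word isomorphism $P\to\widetilde Q$. Composing it with the edge-by-edge projection $\widetilde Q\to Q$ proves (4).

### Necessity: $(2)\Rightarrow(1)$

Let $\varphi$ be as in (2), and write $r_i=r_\varphi(T^ix)$. Whenever $r_i<\infty$, let $y_i$ be the output that the window $x_{[i-r_i,i+r_i]}$ determines almost surely. This defines $y=\varphi(x)$ at every point where all $r_i$ are finite, including periodic points with that property. For an interval $I$, put
$$D(I)=\sum_{i\in I}\bigl(\log q(y_i)-\log p(x_i)\bigr),\qquad J(I)=\#\{i\in I:[i-r_i,i+r_i]\not\subseteq I\}.$$
The information inequality of Harvey and Peres [HP, §§2, 6] takes the form
$$D(I)\ge-C(1+J(I)).\tag{14}$$
To prove it, note that the cylinder $[x_I]$ has measure at least $c\,p(x_I)$. Up to a null set, it maps into the set of sequences that agree with $y$ on $I$ outside the $J(I)$ exceptional sites. That set has measure at most $(|E_Q|/\min_e q(e))^{J(I)}q(y_I)$. Taking logarithms gives (14).

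Call a closed path $\gamma$ *good* if all $r_i$ are finite on its periodic extension. It then has an image $\varphi\gamma$, a closed path of the same length.

**Lemma 9.** *Every good closed path satisfies $p(\gamma)=q(\varphi\gamma)$.*

*Proof.* Put $\delta=\log q(\varphi\gamma)-\log p(\gamma)$. On the periodic extension of $\gamma$, the quantity $J$ is bounded. Applying (14) to many periods gives $\delta\ge0$. Suppose that $\delta>0$.

Define
$$L_a^-=\#\{i<a:i+r_i\ge a\},\qquad L_a^+=\#\{i\ge a:i-r_i<a\}.$$
These depend only on $x_{(-\infty,a)}$ and $x_{[a,\infty)}$ respectively. Both have finite mean. By the Markov property there is an $L$, independent of $j$, such that each event
$$\mathcal E_j=\{x_{[0,j|\gamma|)}=\gamma^j,\ L_0^-\le L,\ L^+_{j|\gamma|}\le L\}$$
has positive probability. On $\mathcal E_j$, the output on $[0,j|\gamma|)$ agrees with $(\varphi\gamma)^j$ except at boundedly many sites. So $D([0,j|\gamma|))\ge j\delta-C'$, with $C'$ independent of $j$.

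In a typical sequence, greedily choose disjoint intervals $[a_m,b_m)$, $m\ge1$, to the right of 0 that carry translates of $\mathcal E_j$. The ergodic theorem gives $a_m=O(m)$. On each gap, $J([b_m,a_{m+1}))\le2L$. If $j$ is large, (14) gives
$$D([a_m,a_{m+1}))\ge j\delta-C'-C(1+2L)\ge1.$$
Thus $\limsup_n D([0,n))/n>0$. But this ratio tends to the difference of the entropies, which is 0. ∎

We finish by comparing the chains on a long cycle, a device used by Gabor [Ga] for i.i.d. processes. Let $n$ run through multiples of both periods. Let $\mu_{P,n}$ be the law on closed paths of length $n$ that is proportional to $p(\gamma)$, and regard these paths as periodic sequences.

A path $\sigma$ from $i$ to $j$ of length $n-g$ occurs at a specified position with probability $p(\sigma)P_1^g(j,i)/\operatorname{tr}P_1^n$. The convergence theorem for finite chains therefore gives:

> $(*)$ On an interval of length $n-g$, the laws $\mu_{P,n}$ and $\mu_P$ differ by $O(e^{-cg})$ in total variation. The same holds for $Q$.

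Call a quantity *negligible* if it is $O(n^{-a})$ for every $a$. Fix $j\ge1$ and put $m=\lfloor n/(4j)\rfloor$. By hypothesis, $\mu_P(r_0>m)$ is negligible. By $(*)$ and a union bound,
$$\mu_{P,n}\bigl(\max_ir_i>m\bigr)\text{ is negligible.}\tag{15}$$

**The groups.** Fix a loop $\alpha$ at a vertex $o$ of $P$. The period of the factor $Q$ divides that of $P$, so $|\alpha|$ is a multiple of both periods. The loops $\gamma$ of length $n$ at $o$ have total $p$-weight bounded away from zero for large $n$. By (15) at lengths $n$ and $n+|\alpha|$, those for which $\gamma$ or $\alpha\gamma$ is not good have total weight tending to zero.

So both are good for some $\gamma$. By Lemma 9, $\operatorname{wt}(\alpha)=\operatorname{wt}(\alpha\gamma)-\operatorname{wt}(\gamma)\in\Lambda_Q$. Hence $\Lambda_P\subseteq\Lambda_Q$.

**The beta functions.** Let $f_i=\log q(y_i)$ if $r_i\le m$, and $f_i=0$ otherwise. This is a uniformly bounded function of $x_{[i-m,i+m]}$.

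Any $j$ sites on the $n$-cycle leave a gap of length at least $n/j$. So they lift to integers $i_1,\dots,i_j$ whose radius-$m$ windows lie in one interval of length at most $n-n/(2j)+1$. By $(*)$ and the tail bound on $r_0$, the following quantities differ negligibly, uniformly in the sites:
$$\mathbb E_{\mu_{P,n}}\prod_lf_{i_l},\qquad \mathbb E_{\mu_P}\prod_lf_{i_l},\qquad \mathbb E_{\mu_Q}\prod_l\log q(y_{i_l}),\qquad \mathbb E_{\mu_{Q,n}}\prod_l\log q(y_{i_l}).$$
By (15) and Lemma 9, $\sum_{i=1}^nf_i=\log p(\gamma)$ outside a set of negligible $\mu_{P,n}$-measure. Both sides are always $O(n)$. Summing over the $n^j$ choices of sites gives
$$\mathbb E_{\mu_{P,n}}(\log p(\gamma))^j-\mathbb E_{\mu_{Q,n}}(\log q(\gamma))^j\longrightarrow0.\tag{16}$$

The first expectation is the $j$th derivative of $\operatorname{tr}P_s^n/\operatorname{tr}P_1^n$ at $s=1$. If $d$ is the period of $P$, then
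$$\operatorname{tr}P_s^n=d\,\beta_P(s)^n+O(e^{-cn})$$
uniformly for complex $s$ near 1. The same holds for $Q$, with its own period. By Cauchy's estimates, (16) says that $(\beta_P^n-\beta_Q^n)^{(j)}(1)\to0$ for every $j$.

We have $\beta_P(1)=\beta_Q(1)=1$. If $j$ were the first order at which their derivatives at 1 differ, then
$$(\beta_P^n-\beta_Q^n)^{(j)}(1)=n\bigl(\beta_P^{(j)}(1)-\beta_Q^{(j)}(1)\bigr),$$
which does not tend to zero. So all derivatives agree. Both functions are real analytic on $\mathbb R$, and therefore $\beta_P=\beta_Q$. ∎
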